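\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ter}[thm]{Terminology}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\uZ}{\underline{\ZZ}}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fG}{\mathfrak G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
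\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}

\title{On the failure of Rost nilpotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Rost nilpotence principle predicts that an endomorphism of the Chow motive of a smooth projective variety is nilpotent as soon as it vanishes over a field extension. We disprove it. The motive of a product of two explicit quartic del Pezzo surfaces over $\QQ$ has a non-zero direct summand which vanishes over $\QQ(\sqrt2,\sqrt3)$. More generally, the principle fails with $\FF_p$-coefficients for every prime $p$, over every infinite finitely generated field of characteristic different from $p$. We construct the summands by multiplying Galois modules with disjoint supports. We detect them in the Bredon homology of a finite equivariant cell complex, which for the del Pezzo surfaces is the topological mirror of a non-split torus.
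\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of Rost \cite{Ro} says that a self-correspondence of a smooth projective quadric which dies over a field extension is nilpotent. It allows one to carry motivic decompositions from a splitting field down to the ground field, and this is how the Rost motive is constructed. The statement makes sense for every smooth projective variety.

\begin{ter}
Let $X$ be a smooth projective variety of dimension $d$ over a field $F$, and let $\End(X)=\CH^d(X\times X)$ be the endomorphism ring of its Chow motive. We say that $X$ satisfies \emph{Rost nilpotence} if, for every field extension $E/F$, the kernel of $\End(X)\to\End(X_E)$ consists of nilpotent elements. The version with \emph{$\FF_p$-coefficients} is obtained by reducing all Chow groups modulo $p$.
\end{ter}

Whether this always holds is a long-standing question. It holds for projective homogeneous varieties \cite{CGM}, for generically split motives \cite{VZ}, for surfaces in characteristic zero \cite{Gi10,Gi14}, and for several classes of threefolds \cite{RS,Di}. Rosenschon and Sawant \cite{RS} proved an \'etale analogue for all smooth projective varieties over a perfect field. To our knowledge, no counterexample was known.

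Our first counterexample is built from the following surfaces. Given a field $F$ of characteristic different from $2$ and $a,b\in F^\times$ with $ab\neq\pm1$, let $S(a,b)\subseteq\PP^4_F$ be the quartic del Pezzo surface
\begin{equation}\label{eq:S}
x_0^2+x_1^2+x_2^2=a\,y_1^2+b\,y_2^2,\qquad (1+ab)\,x_1x_2=2ab\,y_1y_2 .
\end{equation}
The parameters are chosen with the help of a valuation.

\begin{defn}
Let $p$ be a prime and let $F$ contain a primitive $p$-th root of unity. A \emph{$p$-datum} $(v,b)$ on $F$ consists of a discrete valuation $v$, with residue field $\kappa$ of characteristic different from $p$, and a unit $b$ whose residue is not a $p$-th power in $\kappa$. A $2$-datum is \emph{special} if $b=1+u^2$ for some $u\in F$.
\end{defn}

Special $2$-data exist on all infinite finitely generated fields of characteristic different from $2$, and on all $\ell$-adic fields with $\ell$ odd (Lemma~\ref{lem:data}).

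\begin{thmx}[Theorem~\ref{thm:main}]\label{thmA}
Let $(v,b)$ be a special $2$-datum on $F$ and let $v(a)=1$. Put
\[X=S(a,b)\times S(ab,b),\qquad E=F(\sqrt a,\sqrt b).\]
There is an idempotent $e\in\End(X)$ which is non-zero modulo $2$ and satisfies $e_E=0$. In particular, the geometrically rational fourfold $X$ violates Rost nilpotence, both integrally and with $\FF_2$-coefficients.
\end{thmx}

For $F=\QQ$ one may take the $3$-adic valuation, $a=3$ and $b=2$. The two surfaces are then
\begin{align*}
x_0^2+x_1^2+x_2^2&=3y_1^2+2y_2^2, & 7x_1x_2&=12y_1y_2,\\
x_0^2+x_1^2+x_2^2&=6y_1^2+2y_2^2, & 13x_1x_2&=24y_1y_2.
\end{align*}
Each of them satisfies Rost nilpotence by \cite{Gi10}, so the principle is not stable under products. The motive $(X,e)$ has no \'etale cohomology, and yet none of its tensor powers vanishes (Corollary~\ref{cor:applications}).

At the cost of a larger dimension, the same happens at every prime.

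\begin{thmx}[Theorem~\ref{thm:allprimes}]\label{thmB}
Let $p$ be a prime and $F$ an infinite finitely generated field of characteristic different from $p$. There are a smooth projective $F$-rational variety $X$ and an idempotent $e\in\End(X)$ which is non-zero modulo $p$ and vanishes over a finite Galois extension of $F$.
\end{thmx}

We do not know whether there is a counterexample in dimension three.

\subsection*{The equivariant story}

Part of the method resembles the work of Bai, Carmeli, Juran and Riedel \cite{BCJR}. They attach to a torus $T$ with character lattice $\Lambda$ the space $\fT(T)=\Lambda_\RR/\Lambda$ with its Galois action, called the \emph{topological mirror}. They show that the $K$-theory of $T$ is the genuine equivariant homology of this finite complex. In degree zero this gives a Bredon homology group, in accordance with the earlier formula of Merkurjev and Panin \cite{MP}.

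We too record a Galois-twisted geometry by a finite equivariant cell complex and evaluate it with Mackey coefficients. We then compare two invariants of a motive that splits over $E$.

\begin{enumerate}
\item The first is the Galois module formed by its Chow groups over $E$. If this module is free, then the motive is the sum of an Artin--Tate motive and a motive that vanishes over $E$ (Proposition~\ref{prop:split}).
\item The second is a map from its zero-cycles to the Bredon homology of a complex that describes a degeneration (Proposition~\ref{prop:sp}).
\end{enumerate}

The two behave differently under products. A tensor product of non-free modules can be free, whereas our Bredon classes are non-zero modulo $p$ and remain so under external products. For the surfaces above, the second invariant takes the following form.

\begin{thmx}[Theorem~\ref{thm:mirror}]\label{thmC}
Let $(v,b)$ be a special $2$-datum on $F$, let $T$ be the torus $x^2-by^2=1$, and let $v(a_1)=\dots=v(a_n)=1$. Then
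\[K_0(T^n)\cong H_0^{C_2}(\fT(T)^n;\uZ)\]
is a direct summand of $\CH_0\bigl(S(a_1,b)\times\dots\times S(a_n,b)\bigr)$.
\end{thmx}

The theorem of \cite{BCJR} is used only to identify the Bredon group with $K_0(T^n)$. Several other ingredients have precedents. That modules with disjoint supports have a projective tensor product goes back to Carlson and Avrunin--Scott \cite{Ca,AS}; we need only an elementary case. Gorchinskiy and Orlov \cite{GO} used products in a similar spirit, with torsion of coprime orders, to construct phantom categories. Non-zero \emph{mixed} motives which vanish over a finite extension are well known, since acyclic complexes of permutation modules give such objects; see Balmer and Gallauer \cite{BG}. The difficulty here is to find a pure one. Finally, detecting zero-cycles on the components of a special fibre is a standard technique; see for instance \cite{Da,EW}.

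\subsection*{Outline}
Section~\ref{sec:prelim} collects background on correspondences, Bredon homology and valuations. The two invariants are set up in Section~\ref{sec:general}. We compute them for the surfaces $S(a,b)$ in Section~\ref{sec:dp}, which proves Theorems~\ref{thmC} and~\ref{thmA}. In Section~\ref{sec:odd} we replace the surfaces by fibrations in non-split toric varieties, prove Theorem~\ref{thmB}, and record some consequences.

\subsection*{Conventions}
\begin{enumerate}
\item Chow groups have integral coefficients. For an abelian group $A$ we write $A_{(p)}=A\otimes\ZZ_{(p)}$ and $A/p=A\otimes\FF_p$.
\item Varieties are geometrically integral.
\item Groups act diagonally on products and tensor products, and $C_p$ is the cyclic group of order $p$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Correspondences and transfers}

Let $X$ be a smooth projective $F$-variety and $E/F$ a finite Galois extension with group $G$. We write $\tr$ for pushforward from $E$ to $F$. For $\phi\in\End(X_E)$, $\psi\in\End(X)$ and $z\in\CH_0(X)$, base change and the projection formula give
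\begin{equation}\label{eq:tr}
\begin{gathered}
\tr(\phi)_E=\sum_{\gamma\in G}\gamma\phi,\qquad \tr(\psi_E)=|G|\,\psi,\qquad \tr(\phi)_*z=\tr(\phi_*z_E),\\
\tr(\phi)\circ\psi=\tr(\phi\circ\psi_E),\qquad \psi\circ\tr(\phi)=\tr(\psi_E\circ\phi).
\end{gathered}
\end{equation}

A smooth projective variety $Y$ is \emph{split} if its motive is a sum of Tate motives. In this case $\CH^*(Y)$ is free of finite rank, does not change under field extension, and carries a unimodular intersection pairing. Moreover, the K\"unneth formula holds, $\deg\colon\CH_0(Y)\to\ZZ$ is an isomorphism, and
\begin{equation}\label{eq:end}
\End(Y)\cong\bigoplus_j\End_\ZZ(\CH^j(Y)).
\end{equation}
Products of split varieties are split.

\begin{lem}\label{lem:modules}
Let $G$ be a finite $p$-group.
\begin{enumerate}
\item If $M$ is a $\ZZ_{(p)}[G]$-lattice such that $M/p$ is free over $\FF_p[G]$, then every element of $M^G$ has the form $\sum_\gamma\gamma m$.
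\item Let $G=H\times H'$. Suppose that the $\FF_p[G]$-modules $V$ and $V'$ have finite filtrations whose graded pieces are direct summands of modules induced from $H$ and from $H'$, respectively. Then $V\otimes V'$ is free.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the Tate cohomology of $M/p$ vanishes, so $p$ acts invertibly on $\widehat H^0(G,M)$. This group is killed by $|G|$ and hence is zero.

In (2), Mackey's formula shows that the tensor product of a module induced from $H$ and a module induced from $H'$ is induced from $H\cap H'=1$. Thus $V\otimes V'$ is an iterated extension of projective modules. Over $\FF_p[G]$, projective modules are free.
\end{proof}

\subsection{Bredon homology and the topological mirror}

For a finite group $G$ and a $G$-CW complex $\mathfrak X$, the Bredon homology $H_*^G(\mathfrak X;\uZ)$ with coefficients in the constant Mackey functor is the homology of the complex $C_*(\mathfrak X)^G$ of invariant cellular chains.

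\begin{thm}[\cite{BCJR}, see also \cite{MP}]\label{thm:BCJR}
If the torus $T$ is split by a finite Galois extension with group $G$, then $K_0(T)\cong H_0^G(\fT(T);\uZ)$.
\end{thm}

\begin{defn}
Let $\fG_{p,r}$ be the $C_p$-graph with fixed vertices $1,\dots,r$ and, for each $j<r$, one free orbit of edges joining $j$ to $j+1$.
\end{defn}

If $T$ is the torus $x^2-by^2=1$ with $b$ a non-square, then $\fT(T)$ is a circle on which $C_2$ acts by a reflection. Hence $\fT(T)=\fG_{2,2}$ and $\fT(T^n)=\fG_{2,2}^n$.

\begin{lem}\label{lem:bredon}
The group $H_0^{C_p}(\fG_{p,r}^n;\uZ)$ is generated by classes $[J]$ for $J\in\{1,\dots,r\}^n$, subject only to the relations $p[J]=p[J']$. In particular
\[H_0^{C_p}(\fG_{p,r}^n;\uZ)/p\cong(\FF_p^r)^{\otimes n}.\]
\end{lem}
\begin{proof}
In the product cell structure the vertices are fixed and all other cells are permuted freely. The boundary of an orbit of edges is $p$ times the difference of its two endpoints, and the $1$-skeleton is connected.
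\end{proof}

\subsection{Valuations}

\begin{lem}\label{lem:data}
Let $F$ be an infinite finitely generated field containing a primitive $p$-th root of unity. Then $F$ has a $p$-datum, which can be chosen special if $p=2$. Finite extensions of $\QQ_\ell$ with $\ell$ odd also have special $2$-data.
\end{lem}
\begin{proof}
A prime divisor on a normal model of $F$ over $\ZZ[1/p]$ gives a discrete valuation. Its residue field $\kappa$ is finitely generated and contains a primitive $p$-th root of unity.

If $\kappa$ is infinite, Hilbert's irreducibility theorem gives an element which is not a $p$-th power, and for $p=2$ one of the form $1+u^2$. If $\kappa$ is finite, then $p$ divides $|\kappa^\times|$, so again some element is not a $p$-th power. For $p=2$ this element is a sum of two non-zero squares, and dividing by one of them puts it in the form $1+u^2$. The finite case also covers $\ell$-adic fields.
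\end{proof}

Our zero-cycles will be tested over the following extension.

\begin{cons}\label{cons:L}
Let $(v,b)$ be a $p$-datum on $F$ with uniformizer $\varpi$. Give the rational function field $F(\alpha)$ the Gauss valuation, adjoin $\rho$ with $\rho^p=\varpi/\alpha$, and complete. This gives a complete discrete valuation ring $R$ with uniformizer $\rho$, fraction field $L$ and residue field $k=\kappa(\alpha)$.

Every $a\in F$ with $v(a)=1$ can be written as
\[a=a_0\rho^p,\qquad a_0\in R^\times,\qquad \bar a_0\in\kappa^\times\alpha.\]
The symbol $(\bar a_0,\bar b)\in\Br(k)$ of degree $p$ is non-zero, because its residue at $\alpha=0$ is given by the class of $\bar b$. Hence every finite extension of $k$ that splits it has degree divisible by $p$.
\end{cons}

\section{Splitting and detecting motives}\label{sec:general}

This section contains the two general statements on which all our examples rest. The first produces idempotents that vanish over an extension. The second gives a way to see that they are non-zero.

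\subsection{Splitting off the Artin--Tate part}

\begin{prop}\label{prop:split}
Let $E/F$ be a Galois extension whose group $G$ is a finite $p$-group. Let $X$ be a smooth projective $F$-variety such that $X_E$ is split. Let $\pi\in\End(X)_{(p)}$ be an idempotent, let $Q\subseteq\CH^*(X_E)_{(p)}$ be the image of $\pi_E$, and assume that $Q/p$ is free over $\FF_p[G]$.

Then there is an idempotent $e\in\End(X)$, killed by $|G|$, such that $e_E=0$ and
\[e_*z=\pi_*z\in\CH_0(X_L)_{(p)}\]
for every field extension $L/F$ and every $z\in\CH_0(X_L)_{(p)}$ of degree zero.
\end{prop}
\begin{proof}
Write $Q=\bigoplus_jQ^j$ according to codimension. By \eqref{eq:end} we have an isomorphism of $G$-lattices
\[M:=\pi_E\circ\End(X_E)_{(p)}\circ\pi_E\cong\bigoplus_j(Q^j)^\vee\otimes Q^j.\]
Each $Q^j/p$ is a direct summand of $Q/p$, so $M/p$ is free. Since $\pi_E\in M^G$, Lemma~\ref{lem:modules} gives $\phi\in M$ with $\pi_E=\sum_\gamma\gamma\phi$.

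Put $\varepsilon=\tr(\phi)$. By \eqref{eq:tr} we have $\varepsilon_E=\pi_E$. Since $\pi_E$ is the unit of the ring $M$, the same formulas give
\[\varepsilon\circ\varepsilon=\varepsilon\circ\pi=\pi\circ\varepsilon=\tr(\phi)=\varepsilon.\]
Thus $e=\pi-\varepsilon$ is an idempotent with $e_E=0$, and $|G|e=\tr(e_E)=0$. The torsion subgroup of $\End(X)_{(p)}$ is the $p$-primary torsion subgroup of $\End(X)$. We may therefore regard $e$ as an idempotent of $\End(X)$.

Finally, $z$ vanishes over each field factor of $E\otimes_FL$, because it has degree zero and $X_E$ is split. Hence $\varepsilon_*z=\tr(\phi_*z_{E\otimes L})=0$.
\end{proof}

\begin{rem}
The correspondence $\phi$ is a sum of external products, so $\varepsilon$ factors through a sum of Tate twists of the motive of $\Spec E$. In other words, the summand $(X,\varepsilon)$ is Artin--Tate. Rost nilpotence would force it to be all of $(X,\pi)$.
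\end{rem}

\subsection{Specializing zero-cycles to Bredon homology}

Let $R$ be a discrete valuation ring with fraction field $L$ and residue field $k$.

\begin{defn}
Let $\cX$ be a proper $R$-scheme. A \emph{$p$-separated cover} of $\cX_k$ is a cover by closed subsets $Y_1,\dots,Y_r$ such that every closed point lying on two of them has degree divisible by $p$ over $k$.
\end{defn}

\begin{prop}\label{prop:sp}
Let $\cX_1,\dots,\cX_n$ be proper $R$-schemes whose special fibres have $p$-separated covers $Y_{i,1},\dots,Y_{i,r}$. There is a homomorphism
\[\spe\colon\CH_0(\cX_{1,L}\times\dots\times\cX_{n,L})\longrightarrow H_0^{C_p}(\fG_{p,r}^n;\uZ)\]
which sends an $L$-point to $[j_1,\dots,j_n]$ whenever its $i$-th coordinate reduces into $Y_{i,j_i}$ for all $i$.
\end{prop}
\begin{proof}
Let $\cX$ be the product of the $\cX_i$ over $R$. The specialization map $\CH_0(\cX_L)\to\CH_0(\cX_k)$ of \cite[\S20.3]{Fu} sends an $L$-point to its reduction.

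The closed sets $Y_J=\prod_iY_{i,j_i}$ cover $\cX_k$. Send a closed point $x\in Y_J$ to $\deg(x)[J]$. If $x$ also lies on $Y_{J'}$ with $J'\neq J$, then one of its projections lies on two members of a $p$-separated cover. Hence $p$ divides $\deg(x)$, and Lemma~\ref{lem:bredon} shows that the assignment is well defined.

Every integral curve in $\cX_k$ is proper and lies in a single $Y_J$, so its principal divisors are sent to zero. We obtain a homomorphism on $\CH_0(\cX_k)$, which we compose with specialization.
\end{proof}

\section{Quartic del Pezzo surfaces}\label{sec:dp}

Throughout this section $(v,b)$ is a special $2$-datum on $F$, with $b=1+u^2$. We first determine the Picard lattice of $S(a,b)$ modulo $2$. We then locate the topological mirror among its zero-cycles, and combine the two computations.

\subsection{The Picard lattice}

Fix $a$ with $v(a)=1$ and write $S=S(a,b)$. Put
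\[t=\frac{2ab}{1+ab},\qquad c=\frac{1-ab}{1+ab},\qquad\text{so that}\qquad ab-t^2=abc^2\neq0.\]
The second equation in \eqref{eq:S} reads $x_1x_2=t\,y_1y_2$. In suitable coordinates the pencil of quadrics containing $S$ has discriminant
\[\lambda(\lambda^2-\mu^2)(ab\lambda^2-t^2\mu^2).\]
This form has five distinct roots, so $S$ is smooth. In the coordinates $(x_0:x_1:x_2:y_1:y_2)$, the surface has the rational points
\begin{equation}\label{eq:points}
o_1=(1:u:0:0:1),\qquad o_2=(1:0:u:0:1).
\end{equation}

The extension $E=F(\sqrt a,\sqrt b)$ is biquadratic. Its group $G$ is generated by $g$ and $h$, where $g$ negates $\sqrt a$ and fixes $\sqrt b$, while $h$ fixes $\sqrt a$ and negates $\sqrt b$.

\begin{prop}\label{prop:pic}
The surface $S_E$ is split. The $G$-module $\Pic(S_E)/2$ has a filtration with three graded pieces, each isomorphic to $\FF_2[G/H]$ for $H=\Gal(E/F(\sqrt{ab}))$.
\end{prop}
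\begin{proof}
The function $\xi=x_1/y_1=ty_2/x_2$ defines a conic bundle $S\to\PP^1$. Its fibres over $0$ and $\infty$ are the smooth conics $x_0^2+x_2^2=ay_1^2$ and $x_0^2+x_1^2=by_2^2$. The other fibres are
\[x_0^2=(a-\xi^2)\,y_1^2+(b-t^2/\xi^2)\,y_2^2.\]
So there are four singular fibres. Over $\xi=\pm\sqrt a$ they consist of the two lines $x_0=\pm c\sqrt b\,y_2$. Over $\xi=\pm t/\sqrt b$ they consist of the two lines $x_0=\pm c\sqrt a\,y_1$. All these lines are defined over $E$.

Choose a line $\ell_1$ over $\sqrt a$ and a line $\ell_3$ over $t/\sqrt b$, and put $\ell_2=g\ell_1$ and $\ell_4=h\ell_3$. Contracting these four lines gives a smooth conic bundle over $\PP^1_E$. Its class in $\Br(\PP^1_E)=\Br(E)$ vanishes, since there is a rational point. Thus $S_E$ is the blow-up of a Hirzebruch surface in four rational points, and is split.

The group $\Pic(S_E)$ has a basis $f,s,\ell_1,\dots,\ell_4$, where $f$ is the class of a fibre and $s$ is pulled back from a section of the Hirzebruch surface. The class $f$ is invariant, and
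\begin{align*}
g\ell_1&=\ell_2,& g\ell_2&=\ell_1,& g\ell_3&=f-\ell_3,& g\ell_4&=f-\ell_4,\\
h\ell_1&=f-\ell_1,& h\ell_2&=f-\ell_2,& h\ell_3&=\ell_4,& h\ell_4&=\ell_3.
\end{align*}
The canonical class is invariant and equals $-2s+\sum_i\ell_i$ up to a multiple of $f$. This forces
\[gs=s+f-\ell_3-\ell_4,\qquad hs=s+f-\ell_1-\ell_2.\]

Now work modulo $2$. The classes $f$, $m=\ell_1+\ell_2$ and $m'=\ell_3+\ell_4$ are invariant. Put $v_1=s+\ell_1+\ell_3$, $v_2=s$ and $v_3=\ell_3$, and let $w_j=(g-1)v_j$. The formulas above give
\[
\begin{array}{c|ccc}
 & v_1 & v_2 & v_3\\ \hline
g-1 & w_1=m+m' & w_2=f+m' & w_3=f\\
h-1 & w_1 & w_2+w_1 & w_3+w_2
\end{array}
\]
The six classes $v_j,w_j$ form a basis, and the $w_j$ are invariant. Filter by the spans of $v_1,w_1,\dots,v_j,w_j$. On the $j$-th graded piece both $g$ and $h$ interchange $v_j$ and $v_j+w_j$. This piece is therefore $\FF_2[G/\langle gh\rangle]$, and $\langle gh\rangle=H$.
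\end{proof}

\subsection{Zero-cycles via the topological mirror}

The hyperplane section $y_1=0$ of $S$ is the union of two smooth conics, one in the plane $y_1=x_2=0$ and one in the plane $y_1=x_1=0$. The first contains $o_1$ and the second contains $o_2$. They meet in the closed point
\[o=\{x_1=x_2=y_1=0,\ x_0^2=by_2^2\},\]
whose residue field is $F(\sqrt b)$. The geometric dual graph of this curve, with its Galois action, is thus the mirror $\fT(T)=\fG_{2,2}$ of the torus $T\colon x^2-by^2=1$. Both conics are projective lines over $F$, so
\begin{equation}\label{eq:two}
2[o_1]=[o]=2[o_2]\in\CH_0(S).
\end{equation}

\begin{thm}\label{thm:mirror}
Let $v(a_1)=\dots=v(a_n)=1$ and $X=\prod_iS(a_i,b)$. The assignment $[j_1,\dots,j_n]\mapsto[o_{j_1}]\times\dots\times[o_{j_n}]$ defines a split injection
\[\iota\colon K_0(T^n)\cong H_0^{C_2}(\fT(T)^n;\uZ)\longrightarrow\CH_0(X).\]
\end{thm}
\begin{proof}
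The isomorphism is Theorem~\ref{thm:BCJR}, and $\iota$ is well defined by \eqref{eq:two} and Lemma~\ref{lem:bredon}.

To find a retraction, take $R$, $L$ and $k$ from Construction~\ref{cons:L}. Consider one factor $S=S(a,b)$ and write $a=a_0\rho^2$. In terms of the coordinate $y=\rho y_1$, the equations of $S_L$ become
\[x_0^2+x_1^2+x_2^2=a_0y^2+by_2^2,\qquad x_1x_2=(t/\rho)\,yy_2.\]
Since $v(t)=1$, we have $t/\rho\in\rho R$. Hence these equations define a proper $R$-scheme whose special fibre is covered by the two quadric surfaces
\[Y_1=\{x_2=0\},\qquad Y_2=\{x_1=0\}.\]
Their intersection is the conic $x_0^2=\bar a_0y^2+\bar by_2^2$. By Construction~\ref{cons:L}, all of its closed points have even degree, so the cover is $2$-separated. By \eqref{eq:points}, the point $o_j$ reduces into $Y_j$.

Base change to $L$ followed by the map $\spe$ of Proposition~\ref{prop:sp} is therefore left inverse to $\iota$.
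\end{proof}

\subsection{The counterexample}

\begin{thm}\label{thm:main}
Let $v(a)=1$, $X=S(a,b)\times S(ab,b)$ and $E=F(\sqrt a,\sqrt b)$. Consider the zero-cycle
\[z=([o_1]-[o_2])\times([o_1]-[o_2])\in\CH_0(X).\]
Then $z$ is non-zero modulo $2$, and there is an idempotent $e\in\End(X)$ with $e_E=0$ and $e_*z=z$. In particular, $e$ is non-zero modulo $2$.
\end{thm}
\begin{proof}
We have $z=\iota([1,1]-[1,2]-[2,1]+[2,2])$. This class is non-zero modulo $2$ by Lemma~\ref{lem:bredon} and Theorem~\ref{thm:mirror}.

Call the two factors $S$ and $S'$. The correspondence
\[\pi_S=[\Delta]-[o_1\times S]-[S\times o_1]\in\End(S)\]
is an idempotent. It fixes every zero-cycle of degree zero, and it projects $\CH^*(S_E)$ onto $\Pic(S_E)$. Define $\pi_{S'}$ in the same way and put $\pi=\pi_S\times\pi_{S'}$. Then $\pi_*z=z$.

The field $F(\sqrt{ab},\sqrt b)$ attached to $S'$ is again $E$. So both surfaces are split over $E$ by Proposition~\ref{prop:pic}, and the image of $\pi_E$ is
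\[Q=\Pic(S_E)\otimes\Pic(S'_E).\]
By the same proposition, the reductions modulo $2$ of the two factors are filtered by modules induced from
\[H=\Gal(E/F(\sqrt{ab}))\qquad\text{and}\qquad H'=\Gal(E/F(\sqrt a)),\]
respectively. Since $G=H\times H'$, Lemma~\ref{lem:modules} shows that $Q/2$ is free.

Proposition~\ref{prop:split} now gives an idempotent $e\in\End(X)$ with $e_E=0$ and $e_*z=z$ in $\CH_0(X)_{(2)}$. As $2z=0$ by \eqref{eq:two}, the equality holds in $\CH_0(X)$.
\end{proof}

\section{Toric fibrations and odd primes}\label{sec:odd}

For odd $p$ we do not have a motive as small as that of $S(a,b)$ at our disposal. Instead we construct varieties whose degenerations have arbitrarily many separated components, while their Chow groups are induced up to a part of bounded rank. A Young symmetrizer then removes the bounded part without killing the zero-cycles.

In the first two subsections, $p$ is an odd prime and $(v,b)$ is a $p$-datum on $F$.

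\subsection{Fibrations in non-split toric varieties}

Let $K=F(\sqrt[p]b)$. The Weil restriction $R_{K/F}\Gm$ has cocharacter lattice $\ZZ^p$, with $C_p$ permuting the coordinates. The coordinate hyperplanes and the hyperplane $\sum_in_i=0$ cut out an invariant projective fan. Choose a smooth projective invariant subdivision of it, which exists by equivariant resolution of fans \cite{CTHS}.

By Galois descent we obtain a smooth projective toric compactification $Z$ of $R_{K/F}\Gm$ on which the norm extends to a morphism
\[\nu\colon Z\longrightarrow\PP^1.\]
Since $K/F$ is unramified at $v$, the same fan defines a model $\nu\colon\cZ\to\PP^1$ over the valuation ring. After base change to $K$, we have $\nu^{-1}(\Gm)\cong\Gm\times Z_1$. Here $Z_1$ is the split smooth projective toric variety given by the cones in the hyperplane $\sum_in_i=0$. Fix an integer
\[r>2\operatorname{rank}\CH^*(Z_1).\]

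\begin{cons}
For $a\in F$ with $v(a)=1$, put
\[\psi(w)=\frac{w^p-a}{(w-1)^p-a},\qquad w_j=x-a^{-j},\qquad \varphi(x)=a^{-1}\prod_{j=1}^r\psi(w_j).\]
Let $X(a)\to\PP^1$ be the pullback of $\nu$ along $\varphi\colon\PP^1\to\PP^1$.
\end{cons}

The zeros and poles of $\varphi$ are the points $a^{-j}+\sqrt[p]a$ and $a^{-j}+1+\sqrt[p]a$, for all $j$ and all choices of the root. They are simple, and each has residue field $F(\sqrt[p]a)$. We denote the set of these geometric points by $\Omega$.

The map $\varphi$ is \'etale over $0$ and $\infty$, and $\nu$ is smooth elsewhere. Hence $X(a)$ is a smooth projective variety. Put
\[E=F(\sqrt[p]a,\sqrt[p]b),\qquad G=\Gal(E/F)\cong C_p\times C_p,\qquad H=\Gal(E/F(\sqrt[p]a)).\]

\begin{prop}\label{prop:lattice}
The variety $X(a)_E$ is split. The $G$-module $\CH^*(X(a)_E)/p$ has a filtration whose associated graded is the direct sum of a trivial module of dimension less than $r$ and a module induced from $H$.
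\end{prop}
\begin{proof}
Write $X=X(a)_E$. The norm-one torus is split over $E$ and acts on $X$. Its fixed locus in $Z_E$ consists of curves that map isomorphically to $\PP^1$ and of rational points over $0$ and $\infty$. So its fixed locus in $X$ is a disjoint union of projective lines and rational points. Apply the motivic Bia{\l}ynicki-Birula decomposition \cite{Br} to a generic one-parameter subgroup. It writes the motive of $X$ as a sum of Tate twists of the motives of the fixed components, so $X$ is split.

Let $V=\CH^*(X)$. Let $i$ be the inclusion of the fibre over $x=\infty$, and let $A\cong\CH^*(Z_1)$ be the Chow group of this fibre. The maps $i^*\colon V\to A$ and $i_*\colon A\to V$ are equivariant and adjoint for the unimodular intersection pairings.

Over $\PP^1\setminus\Omega$ the fibration is a product with fibre $Z_1$. By the localization sequence, $i^*$ is therefore surjective, and its kernel $V_0$ is generated by the cycles supported in the fibres over $\Omega$. By duality, $i_*$ identifies $A$ with $V_0^\perp$. This subgroup lies in $V_0$ because $i^*i_*=0$. Hence $W=V_0/i_*A$ is a unimodular lattice.

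For $\omega\in\Omega$, let $W_\omega\subseteq W$ be generated by the cycles in the fibre over $\omega$. These subgroups generate $W$, and they are pairwise orthogonal because the fibres are disjoint. As the pairing on $W$ is non-degenerate, it follows that $W=\bigoplus_\omega W_\omega$. Every point of $\Omega$ has stabilizer $H$, so $W$ is induced from $H$.

Thus $V$ is filtered by the lattices $A$, $W$ and $A$. Reduce modulo $p$ and refine the filtration by a composition series of each copy of $A/p$. The composition factors are trivial because $G$ is a $p$-group, and there are $2\operatorname{rank}A<r$ of them.
\end{proof}

\begin{prop}\label{prop:model}
Let $R$, $L$ and $k$ be as in Construction~\ref{cons:L}. Then $X(a)_L$ has a proper model over $R$ whose special fibre has a $p$-separated cover $Y_1,\dots,Y_r$. For each $j$ there is a point $o_j\in X(a)(L)$ which reduces into $Y_j$.
\end{prop}
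\begin{proof}
Write $a=a_0\rho^p$. The scalar $\rho$ is an $L$-point of $R_{K/F}\Gm$ of norm $\rho^p$, and so acts on $Z_L$. Let $\cX$ be the closure of $X(a)_L$ under the embedding
\[X(a)_L\longrightarrow(\PP^1_R)^r\times_R\cZ_R,\qquad (x,y)\longmapsto(w_1,\dots,w_r,\rho\cdot y).\]
On its generic fibre we have
\begin{equation}\label{eq:model}
\nu=a_0^{-1}\prod_j\psi(w_j).
\end{equation}

For $j\neq j'$, the difference $w_j-w_{j'}$ is a constant of negative valuation. So at each point of $\cX_k$ at most one of the $w_j$ is finite. Hence the closed sets
\[Y_j=\{w_{j'}=\infty\text{ for all }j'\neq j\}\]
cover $\cX_k$. On the intersection of two of them, all the $w_j$ are infinite. The function $\psi$ is regular along the section $\infty$ of $\PP^1_R$ and has value $1$ there. By \eqref{eq:model}, this intersection therefore maps to the fibre $\nu^{-1}(\bar a_0^{-1})\subseteq\cZ_k$.

That fibre is a smooth compactification of the variety of elements of norm $\bar a_0^{-1}$ in $k(\sqrt[p]{\bar b})$. Suppose it has a point over a finite extension $k'/k$. By smoothness, its dense open subset of elements of norm $\bar a_0^{-1}$ has a point over $k'((s))$. So the symbol $(\bar a_0,\bar b)$ splits over $k'((s))$, and hence over $k'$. By Construction~\ref{cons:L}, $p$ divides $[k':k]$. Thus the cover is $p$-separated.

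Finally, at $x=a^{-j}$ we have $w_j=0$ and $\psi(0)=a/(1+a)$, while the other $w_{j'}$ have negative valuation. Hence $\varphi(a^{-j})\equiv1$ modulo $\rho$. By Hensel's lemma this value is a $p$-th power in $L$, and so a norm. We obtain an $L$-point $o_j$ over $x=a^{-j}$, and it reduces into $Y_j$.
\end{proof}

\subsection{Removing the bounded part}

\begin{lem}\label{lem:young}
There are $n\geq1$ and an idempotent $\sigma\in\ZZ_{(p)}[S_n]$ such that, for every finite-dimensional $\FF_p$-vector space $U$, we have $\sigma U^{\otimes n}=0$ if and only if $\dim U<r$.
\end{lem}
\begin{proof}
Let $\lambda=(r(p-1),(r-1)(p-1),\dots,p-1)$, and let $n$ be its size. The hook lengths in the first column are $rp-1,\dots,2p-1,p-1$. The hook lengths in the row starting with $jp-1$ are the integers between $1$ and $jp-1$ other than the differences $(jp-1)-(j'p-1)$ with $1\le j'<j$. So no hook length is divisible by $p$.

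The Young symmetrizer satisfies $c_\lambda^2=\eta\,c_\lambda$, where $\eta$ is the product of the hook lengths \cite[Lecture~4]{FH}. Put $\sigma=c_\lambda/\eta$. The module $\sigma(\ZZ_{(p)}^m)^{\otimes n}$ is a direct summand of $(\ZZ_{(p)}^m)^{\otimes n}$. Its rank is the dimension of the Schur module $S_\lambda(\QQ^m)$, which is zero exactly when $m<r$ \cite[Theorem~6.3]{FH}. Now reduce modulo $p$.
\end{proof}

\begin{prop}\label{prop:odd}
Let $v(a)=1$ and $X=X(a)^n\times X(ab)^n$. There is an idempotent $e\in\End(X)$ which is non-zero modulo $p$ and vanishes over $E=F(\sqrt[p]a,\sqrt[p]b)$.
\end{prop}
\begin{proof}
The group $S_n\times S_n$ acts on $X$ by permuting the factors. Let $\pi\in\End(X)_{(p)}$ be the image of $\sigma\otimes\sigma$. The field $E$ is the same for $a$ and for $ab$, so $X_E$ is split by Proposition~\ref{prop:lattice}. The image $Q$ of $\pi_E$ satisfies
\[Q/p=\sigma V^{\otimes n}\otimes\sigma V'^{\otimes n},\qquad V=\CH^*(X(a)_E)/p,\quad V'=\CH^*(X(ab)_E)/p.\]

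Filter $V$ as in Proposition~\ref{prop:lattice}. The associated graded is $U\oplus W$, where $U$ is trivial of dimension less than $r$ and $W$ is induced from $H$. The resulting filtration of $V^{\otimes n}$ is stable under $S_n\times G$. Since $\sigma$ is idempotent, the associated graded of $\sigma V^{\otimes n}$ is $\sigma(U\oplus W)^{\otimes n}$.

Write $(U\oplus W)^{\otimes n}=U^{\otimes n}\oplus I$, where $I$ is the sum of the terms having at least one factor $W$. This decomposition is stable under $S_n\times G$. The module $I$ is induced from $H$, and $\sigma U^{\otimes n}=0$ by Lemma~\ref{lem:young}. So the graded pieces of $\sigma V^{\otimes n}$ are direct summands of a module induced from $H$.

The same holds for $V'$, with $H'=\Gal(E/F(\sqrt[p]{ab}))$ in place of $H$. As $G=H\times H'$, Lemma~\ref{lem:modules} shows that $Q/p$ is free. Let $e$ be the idempotent provided by Proposition~\ref{prop:split}.

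It remains to see that $e$ is non-zero modulo $p$. Propositions~\ref{prop:model} and~\ref{prop:sp} give a map
\[\CH_0(X_L)/p\longrightarrow H_0^{C_p}(\fG_{p,r}^{2n};\uZ)/p=(\FF_p^r)^{\otimes n}\otimes(\FF_p^r)^{\otimes n}.\]
It sends the products of the points $o_j$ to the standard basis, compatibly with the permutation action of $S_n\times S_n$. By Lemma~\ref{lem:young}, the element $\sigma\otimes\sigma$ acts non-trivially on the target. So there is such a product $o$ for which $z=\pi_*[o]$ is non-zero modulo $p$.

The cycle $z$ has degree zero, since $r>1$ and so $\sigma$ kills the trivial representation. Hence $e_*z=\pi_*z=z$, and $e$ is non-zero modulo $p$.
\end{proof}

\subsection{Applications}

We first remove the assumption on roots of unity.

\begin{thm}\label{thm:allprimes}
Let $p$ be a prime and $F$ an infinite finitely generated field of characteristic different from $p$. There is a smooth projective $F$-rational variety whose motive has an idempotent endomorphism that is non-zero modulo $p$ and vanishes over a finite Galois extension of $F$.
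\end{thm}
\begin{proof}
Let $F'=F(\zeta_p)$. By Lemma~\ref{lem:data}, together with Theorem~\ref{thm:main} or Proposition~\ref{prop:odd}, there is a smooth projective $F'$-variety $X$ with an idempotent $e$ that is non-zero modulo $p$ and vanishes over a finite separable extension $E/F'$.

Regard $X$ as a smooth projective $F$-scheme. Then $X\times_{F'}X$ is open and closed in $X\times_FX$. So $e$ defines an idempotent endomorphism of the motive of $X$ over $F$, which is still non-zero modulo $p$. It vanishes over the Galois closure of $E/F$.

Embed $X$ in a projective space over $F$ with codimension at least two, and blow it up. By the blow-up formula, a Tate twist of the motive of $X$ is a direct summand of the motive of the resulting rational variety.
\end{proof}

In particular, Rost nilpotence is not a birational invariant. We close with some properties of the four-dimensional example.

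\begin{cor}\label{cor:applications}
Let $X$, $e$ and $z$ be as in Theorem~\ref{thm:main}, and let $N=(X,e)$.
\begin{enumerate}
\item The Chow motive $N$ vanishes over a biquadratic extension, but $N^{\otimes n}\neq0$ for all $n$.
\item For $m$ invertible in $F$, the idempotent $e$ acts as zero on all the groups $H^i_{\text{\rm\'et}}(X,\ZZ/m(j))$. In particular, the \'etale cycle class of $z$ vanishes.
\item If $F$ is a finite extension of $\QQ_\ell$ with $\ell$ odd, then $z$ is a non-zero class in the left kernel of the pairing $\CH_0(X)\times\Br(X)\to\QQ/\ZZ$.
\end{enumerate}
\end{cor}
\begin{proof}
The idempotent $e^{\times n}$ fixes $z^{\times n}$. This cycle is non-zero by Lemma~\ref{lem:bredon} and Theorem~\ref{thm:mirror}, applied with $2n$ factors. This proves (1).

For (2) we argue as in \cite{RS}. The correspondence $e$ acts on the Hochschild--Serre spectral sequence of $X$. It acts as zero on the second page, because it vanishes over the separable closure of $F$. So it acts nilpotently on the abutment, and being idempotent it acts as zero. Since $z=e_*z$, the class of $z$ vanishes.

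For (3), lift a Brauer class to $H^2_{\text{\rm\'et}}(X,\mu_m)$ for a suitable $m$. Its pairing with $z$ is the trace of its cup product with the cycle class of $z$, and this is zero by (2).
\end{proof}

Non-zero classes as in (3) were found by Parimala and Suresh \cite{PS} on conic bundles over curves of positive genus. The variety above is geometrically rational.

\end{document}
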